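\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\title[Smooth sums of nonsmoothable 4-manifolds]{Smooth sums of nonsmoothable\\rational homology 4-spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\CP}{\mathbf{CP}}
\newcommand{\RP}{\mathbf{RP}}
\newcommand{\ks}{\operatorname{ks}}
\newcommand{\sE}{{*E}}

\begin{document}

\begin{abstract}
Teichner showed that the orientable non-spin $S^2$-bundle $E$ over $\RP^2$ has a nonsmoothable partner $\sE$ such that $E\# E$ and $\sE\#\sE$ are simple homotopy equivalent but not stably homeomorphic. The second sum was known to become smoothable after adding copies of $S^2\times S^2$. We smooth it with no stabilization, by gluing rational homology balls. More generally, we decide the smoothability of every connected sum of closed oriented $4$-manifolds with finite cyclic fundamental groups whose intersection form is odd or has signature at most $8$ in absolute value. We obtain arbitrarily large families of smooth rational homology $4$-spheres that are simple homotopy equivalent but not homeomorphic.
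\end{abstract}

\maketitle

\section{Introduction}
Which topological $4$-manifolds carry a smooth structure? Up to connected sum with copies of $S^2\times S^2$, the only obstruction is the Kirby-Siebenmann invariant $\ks\in\Z_2$ (see Freedman-Quinn \cite{FQ}). Without stabilization, gauge theory gives further obstructions (Donaldson \cite{D}, Furuta \cite{Fu}, Friedl-Hambleton-Melvin-Teichner \cite{FHMT}), and there is no general method for producing a smooth structure. A natural test case is the connected sum of two small manifolds with $\ks=1$, since the invariant of the sum vanishes although neither summand is smoothable. Problem 4.82 of Kirby's list \cite{Ki} concerns sums of this kind, and Ruberman-Stern \cite{RSt} smoothed the nonorientable sum ${*\RP^4}\#{*\CP^2}$.

The smallest orientable summands are rational homology spheres. For each even $m\geq 2$, there is exactly one closed oriented topological $4$-manifold $\sE_m$ with $\pi_1=\Z_m$, $b_2=0$ and $\ks=1$ (Hambleton-Kreck \cite{HK}). The manifold $\sE=\sE_2$ is homotopy equivalent to the $S^2$-bundle $E$ over $\RP^2$ whose total space is orientable and not spin. Teichner \cite{T} proved that $E\# E$ and $\sE\#\sE$ are not stably homeomorphic, that is, they remain distinct after adding any number of copies of $S^2\times S^2$. To turn this into a pair of smooth manifolds, one has had to add such copies (cf.~Kasprowski-Powell-Ray \cite{KPR}). The best bound we know is two copies, which comes from a construction of Kreck-L\"uck-Teichner \cite{KLT1} (see Remark~\ref{rem:KLT}). To our knowledge, the smoothability of $\sE\#\sE$ itself has remained open.

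We prove that no stabilization is needed.

\begin{theorem}\label{thm:main}
{\normalfont (1)} For all even $m,n\geq 2$, there is a closed oriented smooth $4$-manifold $X_{m,n}$ such that\\
{\normalfont (a)} $X_{m,n}$ is a rational homology sphere with fundamental group $\Z_m*\Z_n$;\\
{\normalfont (b)} $X_{m,n}$ is homeomorphic to $\sE_m\#\sE_n$;\\
{\normalfont (c)} if $X_{m,n}$ is homeomorphic to a connected sum of two smooth manifolds, then one of them is homeomorphic to $S^4$.\\
{\normalfont (2)} For every $k\geq 1$, there are smooth rational homology $4$-spheres $Y_0,\dots,Y_k$ such that\\
{\normalfont (a)} each $Y_i$ is simple homotopy equivalent to the connected sum of $2k$ copies of $E$;\\
{\normalfont (b)} no two of them are stably homeomorphic.
\end{theorem}

The manifolds $X_{m,n}$ supply the missing case of the following criterion. We regard the zero form as even and diagonalizable, and we allow the trivial group as a cyclic group.

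\begin{theorem}\label{thm:criterion}
Let $M$ be a connected sum of finitely many closed oriented topological $4$-manifolds with finite cyclic fundamental groups. Assume that the intersection form of $M$ is odd or that $\lvert\sigma(M)\rvert\leq 8$. Then $M$ is smoothable if and only if\\
{\normalfont (a)} $\ks(M)=0$, and\\
{\normalfont (b)} the intersection form of $M$ is indefinite or diagonalizable over $\Z$.
\end{theorem}

In particular, when $\sigma(M)=0$, the Kirby-Siebenmann invariant is the only obstruction. For even forms of larger signature we obtain only a sufficient condition (Proposition~\ref{prop:even}). A complete answer in that range would have to decide the $11/8$-conjecture. We do not treat nonorientable sums such as ${*\RP^4}\#{*\RP^4}$.

The idea of gluing two smooth pieces along a homology sphere of Rokhlin invariant one is taken from Kreck-L\"uck-Teichner \cite{KLT1} and Ruberman-Stern \cite{RSt}. Their constructions have nonzero second Betti number. We use instead the rational ball bounded by $\Sigma(2,3,7)$, which goes back to Fintushel-Stern \cite{FS}, in the form given by Kawauchi's construction \cite{Ka} (see also Levine \cite{L}). We alter its fundamental group without changing its boundary, and we show that the resulting balls split off a contractible summand topologically. The splitting takes place inside a simply connected submanifold. Hence we never need topological surgery over the groups $\Z_m*\Z_n$.

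\section{Topological classification}
We collect here the facts about topological $4$-manifolds that we use. Manifolds are connected and oriented, and $\cong$ denotes an orientation-preserving homeomorphism. We write $Q_M$ for the intersection form on $H_2(M;\Z)/\mathrm{Tors}$, and $H$ for the form of $S^2\times S^2$.

The invariant $\ks$ vanishes for smooth manifolds. It is additive under connected sum and under gluing along boundary components. A closed spin $4$-manifold $M$ satisfies
\begin{equation}\label{eq:spin}
\ks(M)\equiv \sigma(M)/8 \pmod 2.
\end{equation}
See \cite[Section 10.2]{FQ} for these properties.

\begin{theorem}[Freedman \cite{F}, Freedman-Quinn \cite{FQ}]\label{thm:F}
{\normalfont (1)} Every unimodular symmetric form over $\Z$ is the intersection form of a closed simply connected $4$-manifold. Such a manifold is determined up to $\cong$ by its form and $\ks$. For an odd form, both values of $\ks$ occur.\\
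{\normalfont (2)} Every integral homology $3$-sphere bounds a compact contractible topological $4$-manifold.\\
{\normalfont (3)} Two compact simply connected $4$-manifolds that are $h$-cobordant relative to their boundary are homeomorphic relative to their boundary.
\end{theorem}

The \emph{$w_2$-type} of a manifold is I if its universal cover is not spin, II if the manifold is spin, and III otherwise.

\begin{theorem}[{Hambleton-Kreck \cite[Theorem C]{HK}}]\label{thm:HK}
A closed oriented topological $4$-manifold with finite cyclic fundamental group is determined up to $\cong$ by its fundamental group, its intersection form, its $w_2$-type and $\ks$.
\end{theorem}

\begin{lemma}\label{lem:type}
Let $M$ be a closed $4$-manifold with $\pi_1(M)=\Z_m$. Then $M$ has type {\normalfont I} if and only if $Q_M$ is odd. If $M$ has type {\normalfont III}, then $m$ is even.
\end{lemma}
\begin{proof}
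The universal cover is spin exactly when $w_2(M)$ vanishes on $\pi_2(M)$. Since $H_2(\Z_m;\Z)=0$, the Hurewicz map $\pi_2(M)\to H_2(M;\Z)$ is onto. The Wu formula now gives the first claim. If $m$ is odd, then $H^2(M;\Z_2)=\mathrm{Hom}(H_2(M;\Z),\Z_2)$, so an even form forces $w_2(M)=0$.
\end{proof}

Surgery on a circle representing $m\in\Z=\pi_1(S^1\times S^3)$ gives a smooth rational homology sphere with fundamental group $\Z_m$. A suitable framing gives a spin manifold, which we call $S_m$. If $m$ is even, the two spin structures of $S^1\times S^3$ agree near the circle. The other framing then gives a non-spin manifold, which we call $E_m$. Theorem~\ref{thm:HK} shows that $E_2\cong E$.

A closed manifold with $\pi_1=\Z_m$, $b_2=0$ and $\ks=1$ has type III, by Lemma~\ref{lem:type} and \eqref{eq:spin}. Theorem~\ref{thm:HK} thus gives the uniqueness of $\sE_m$. In particular,
\begin{equation}\label{eq:reverse}
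-(\sE_m)\cong \sE_m.
\end{equation}

\section{Construction}
This section defines $X_{m,n}$ and proves Theorem~\ref{thm:main}(1)(a)(b). We start by recalling the rational ball of \cite{FS} and \cite{Ka}, together with a decomposition that we need later.

Put
\begin{equation*}
\varphi=\begin{pmatrix}1&1\\1&0\end{pmatrix},\qquad\text{so that}\qquad
\varphi^2=\begin{pmatrix}2&1\\1&1\end{pmatrix}.
\end{equation*}
Let $R$ be the mapping torus of the diffeomorphism $(p,u)\mapsto(\varphi(p),-u)$ of $T^2\times[-1,1]$. It is orientable, because $\det\varphi=-1$. It is a twisted interval bundle over the mapping torus of $\varphi$, and its boundary is the mapping torus of $\varphi^2$. Hence $\pi_1(\partial R)$ is a subgroup of index two in $\pi_1(R)$.

The figure-eight knot $K$ is fibered of genus one with monodromy $\varphi^2$. We may therefore identify $\partial R$ with the $0$-surgery $Y$ on $K$, and we orient $R$ accordingly. Attach a $2$-handle to $Y\times[0,1]$ along a $(-1)$-framed meridian of $K$ in $Y\times\{1\}$. This gives a cobordism $V$ from $Y$ to the $(+1)$-surgery $\Sigma$ on $K$. The homology sphere $\Sigma$ is $\Sigma(2,3,7)$ up to orientation. Its Rokhlin invariant equals the Arf invariant of $K$ (Gonz\'alez-Acu\~na \cite{GA}), which is $1$. Set
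\begin{equation*}
B=R\cup_Y V.
\end{equation*}

\begin{lemma}[{cf.~\cite{FS}, \cite{Ka}, \cite{L}}]\label{lem:B}
{\normalfont (1)} $V$ is simply connected and spin, and $\chi(V)=1$.\\
{\normalfont (2)} $\partial B=\Sigma$, $\pi_1(B)=\Z_2$ and $\chi(B)=1$.
\end{lemma}
\begin{proof}
The meridian normally generates $\pi_1(Y)$, so $\pi_1(V)=1$. It also generates $H_1(Y;\Z)=\Z$. Thus the two spin structures of $Y$ differ along it, and one of them extends over the $2$-handle. Van Kampen's theorem gives $\pi_1(B)=\pi_1(R)/\pi_1(Y)=\Z_2$. The Euler characteristics follow from $\chi(Y)=\chi(R)=0$.
\end{proof}

Next we enlarge the fundamental group. Let $m=2k$, and let $W$ be a compact smooth $4$-manifold with $\pi_1(W)=\langle x\mid x^2\rangle$. Let $t$ generate $\pi_1(S^1\times S^3)$. We denote by $W(m)$ the result of surgery, with either framing, on a circle representing $t^kx^{-1}$ in the interior of $W\#(S^1\times S^3)$.

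\begin{lemma}\label{lem:root}
We have $\pi_1(W(m))=\Z_m$, $\partial W(m)=\partial W$ and $\chi(W(m))=\chi(W)$. If $W$ is closed, then $Q_{W(m)}$ is isomorphic to $Q_W$.
\end{lemma}
\begin{proof}
The fundamental group is $\langle x,t\mid x^2,\ t^k=x\rangle=\Z_{m}$. The connected sum lowers $\chi$ by two, and the surgery raises it by two.

Suppose that $W$ is closed. Then $b_2(W(m))=b_2(W)$, since both manifolds have $b_1=0$. Surfaces representing a basis of $H_2(W;\Z)/\mathrm{Tors}$ can be chosen to miss the circle. So $Q_W$ embeds in $Q_{W(m)}$. A unimodular sublattice of full rank is the whole lattice.
\end{proof}

The group $\pi_1(R)$ maps onto $\pi_1(B)$. In forming $B(m)$, we can and do perform both the connected sum and the surgery away from $V$. Thus $B(m)$ still contains $V$.

\begin{definition}
For even $m,n\geq2$, let $X_{m,n}$ be the smooth closed $4$-manifold $B(m)\cup_\Sigma(-B(n))$.
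\end{definition}

Fix a compact contractible topological $4$-manifold $C$ with $\partial C=\Sigma$.

\begin{lemma}\label{lem:cap}
$B(m)\cup_\Sigma(-C)\cong\sE_m$.
\end{lemma}
\begin{proof}
The fundamental group of $\Sigma$ maps trivially to that of $B(m)$, because the map factors through $\pi_1(V)=1$. Hence the closed manifold has $\pi_1=\Z_m$. Its Euler characteristic is $2$, so $b_2=0$. Its Kirby-Siebenmann invariant is $\ks(C)$.

To compute $\ks(C)$, choose a smooth spin $4$-manifold $W$ with $\partial W=\Sigma$. Applying \eqref{eq:spin} to $W\cup_\Sigma(-C)$ gives $\ks(C)\equiv\sigma(W)/8$. This is the Rokhlin invariant of $\Sigma$, which is $1$.
\end{proof}

We must show that gluing along $\Sigma$ has the same topological effect as capping off both sides and taking a connected sum. The next lemma is a special case of Boyer's classification \cite{B}. We include a direct proof.

\begin{lemma}\label{lem:hcob}
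Let $V_1$ and $V_2$ be compact simply connected spin topological $4$-manifolds with $\chi(V_1)=\chi(V_2)=2$. Suppose that they have the same connected boundary $Y'$, that $H_1(Y';\Z)=\Z$, and that they induce the same spin structure on $Y'$. Then the identity of $Y'$ extends to a homeomorphism $V_1\to V_2$.
\end{lemma}
\begin{proof}
We use integer coefficients. Duality gives $H_3(V_i)=0$ and $H_3(V_i,Y')=0$, and it shows that $H_2(V_i)$ is free. Hence $H_2(V_i)$ and $H_2(V_i,Y')$ are infinite cyclic. All four groups in the exact sequence
\begin{equation*}
0\to H_2(Y')\to H_2(V_i)\to H_2(V_i,Y')\to H_1(Y')\to 0
\end{equation*}
are therefore infinite cyclic. It follows that $H_2(Y')\to H_2(V_i)$ is an isomorphism.

The closed manifold $U=V_1\cup (Y'\times[0,1])\cup(-V_2)$ is simply connected and spin, and $\chi(U)=4$. By Theorem~\ref{thm:F}(1), it is homeomorphic to $S^2\times S^2$. Let $\alpha\in H_2(U)$ be the image of a generator of $H_2(Y')$. Then $\alpha^2=0$. Excision gives $H_3(U,V_1)=0$ and $H_2(U,V_1)=\Z$, so $\alpha$ is nonzero and primitive. Thus $\alpha$ is the class of one of the two factors, up to sign.

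Choose the identification of $U$ with $\partial(S^2\times D^3)$ so that $\alpha$ generates $H_2(S^2\times D^3)$. Both inclusions $V_i\to S^2\times D^3$ are then homology equivalences of simply connected spaces. So $S^2\times D^3$ is an $h$-cobordism between $V_1$ and $V_2$ relative to $Y'$, and Theorem~\ref{thm:F}(3) applies.
\end{proof}

\begin{proposition}\label{prop:split}
There is a homeomorphism $B(m)\cong\sE_m\# C$ that is the identity on $\Sigma$.
\end{proposition}
\begin{proof}
Put $\widehat V=V\cup_\Sigma(-C)$. Let $V_1$ be the complement in $V$ of an open tubular neighborhood of an arc joining its two boundary components. Let $V_2$ be the boundary connected sum of $\widehat V$ and $C$. Both manifolds have boundary $Y'=(-Y)\#\Sigma$, and $H_1(Y';\Z)=\Z$. By Lemma~\ref{lem:B}(1), both are simply connected with Euler characteristic $2$.

The spin structure of $V$ restricts to $V_1$. It also extends over $\widehat V$, because $\Sigma$ has only one spin structure, and so it gives a spin structure on $V_2$. The two induced spin structures on $Y'$ agree on the summand $-Y$, and hence they agree. Lemma~\ref{lem:hcob} gives a homeomorphism $V_1\cong V_2$ relative to $Y'$.

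Now attach a $3$-handle to each side along the connected sum sphere of $Y'$. This turns $V_1$ into $V$, and $V_2$ into the interior connected sum $\widehat V\# C$. Hence $V\cong\widehat V\# C$ relative to the boundary. Extend this homeomorphism by the identity over the rest of $B(m)$, and apply Lemma~\ref{lem:cap}.
\end{proof}

Theorem~\ref{thm:main}(1)(a)(b) is an immediate consequence of the next statement.

\begin{proposition}\label{prop:X}
$X_{m,n}\cong\sE_m\#\sE_n$.
\end{proposition}
\begin{proof}
Proposition~\ref{prop:split}, Lemma~\ref{lem:cap} and \eqref{eq:reverse} give, in turn,
\begin{equation*}
X_{m,n}\cong\sE_m\#\bigl(C\cup_\Sigma(-B(n))\bigr)\cong\sE_m\#\bigl(-(\sE_n)\bigr)\cong\sE_m\#\sE_n.\qedhere
\end{equation*}
\end{proof}

\section{Invariants of summands}
Here we finish the proof of Theorem~\ref{thm:main}. For a closed $4$-manifold $M$ with even intersection form, put
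\begin{equation*}
\tau(M)=\ks(M)+\sigma(M)/8\in\Z_2.
\end{equation*}
This invariant is additive under connected sum and independent of the orientation. It vanishes on spin manifolds by \eqref{eq:spin}. We have $\tau(E_m)=0$ and $\tau(\sE_m)=1$.

The fact that a connected sum remembers the value of $\tau$ on each summand is essentially due to Teichner \cite{T} and Kreck-L\"uck-Teichner \cite{KLT2}. We prove the version we need by using covering spaces.

\begin{lemma}\label{lem:cover}
Let $M=M_1\#\cdots\# M_k$, where each $M_i$ is closed and has an even form and a nontrivial finite cyclic fundamental group. Let $\widehat M\to M$ be the covering associated with $\pi_1(M_i)$.\\
{\normalfont (1)} The complement of an open ball in $M_i$ lifts to a compact submanifold $A\subset\widehat M$ such that $\widehat M-A$ is simply connected and spin.\\
{\normalfont (2)} Every compact subset of $\widehat M$ lies in the interior of a compact connected submanifold whose boundary is a union of $3$-spheres.
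\end{lemma}
\begin{proof}
View $M$ as a $4$-sphere with $k$ open balls removed and the punctured manifolds $M_j$ attached. All these pieces have finite fundamental groups. So the preimages of the $k$ spheres cut any covering of $M$ into compact pieces, which proves (2). In the universal cover, each piece is spin by Lemma~\ref{lem:type}. The pieces are glued along $3$-spheres, so the universal cover is spin.

The punctured $M_i$ has a lift $A$ that carries the whole fundamental group of $\widehat M$. Van Kampen's theorem, applied along the sphere $\partial A$, shows that $\widehat M-A$ is simply connected. It therefore lifts to the universal cover, and so it is spin.
\end{proof}

\begin{proposition}\label{prop:tau}
Let $M_1\#\cdots\# M_k$ and $M'_1\#\cdots\# M'_l$ be homeomorphic sums, both as in Lemma~\ref{lem:cover}. Then $k=l$, and after reordering we have $\tau(M_i)=\tau(M_i')$ for all $i$.
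\end{proposition}
\begin{proof}
Identify both sums with one manifold $M$. By the Kurosh subgroup theorem, the groups $\pi_1(M_i)$ represent the conjugacy classes of maximal finite subgroups of $\pi_1(M)$, each exactly once. The same holds for the groups $\pi_1(M_i')$. Hence $k=l$, and we may assume that $\pi_1(M_i)$ and $\pi_1(M_i')$ are conjugate.

These two subgroups define the same covering $\widehat M$. Let $A,A'\subset\widehat M$ be the lifts given by Lemma~\ref{lem:cover}(1). By Lemma~\ref{lem:cover}(2), there is a compact connected submanifold bounded by $3$-spheres that contains $A\cup A'$ in its interior. Cap off its boundary with balls to get a closed manifold $Z$. The spheres $\partial A$ and $\partial A'$ give two decompositions
\begin{equation*}
M_i\# N\cong Z\cong M_i'\# N'.
\end{equation*}
The manifolds $N$ and $N'$ are spin, because $\widehat M-A$ and $\widehat M-A'$ are spin. Therefore $\tau(M_i)=\tau(Z)=\tau(M_i')$.
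\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}{\normalfont (1)(c)}]
Suppose that $X_{m,n}$ is homeomorphic to $M_1\# M_2$ and that neither summand is homeomorphic to $S^4$. Both summands have $b_1=b_2=0$. By Theorem~\ref{thm:F}(1), neither is simply connected. The group $\Z_m*\Z_n$ has two generators, so Grushko's theorem shows that each $\pi_1(M_i)$ is cyclic. It is finite, because $b_1=0$. Propositions~\ref{prop:X} and \ref{prop:tau} now give $\tau(M_i)=1$. Since $\sigma(M_i)=0$, we get $\ks(M_i)=1$. Thus neither summand is smoothable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}{\normalfont (2)}]
Let $Y_i$ be the smooth connected sum of $i$ copies of $X_{2,2}$ and $2k-2i$ copies of $E$. It is homeomorphic to the sum of $2i$ copies of $\sE$ and $2k-2i$ copies of $E$. The manifold $\sE$ is homotopy equivalent to $E$ (see \cite{T}), and by \eqref{eq:reverse} the equivalence may be taken to preserve orientations. Hence $Y_i$ is homotopy equivalent to $Y_0$. The Whitehead group of $\Z_2$ vanishes, and Whitehead groups are additive under free products (Stallings \cite{St}). So the equivalence is simple, which proves (a).

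Any added copies of $S^2\times S^2$ can be absorbed into one of the $2k$ topological summands without changing its value of $\tau$. Exactly $2i$ of the summands of $Y_i$ have $\tau=1$. Proposition~\ref{prop:tau} therefore gives (b).
\end{proof}

\section{Smoothings of connected sums}
We now prove Theorem~\ref{thm:criterion}. Throughout this section, $M=M_1\#\cdots\# M_k$ is a sum of closed $4$-manifolds with finite cyclic fundamental groups. Let $s$ be the number of summands $M_i$ that have an even form and $\tau(M_i)=1$.

\begin{lemma}\label{lem:normal}
There are a closed simply connected $4$-manifold $N$, a smooth rational homology sphere $P$, and even integers $m_1,\dots,m_s$ such that
\begin{equation*}
M\cong N\# P\#\sE_{m_1}\#\cdots\#\sE_{m_s}.
\end{equation*}
\end{lemma}
\begin{proof}
It suffices to treat one summand $M_i$, with fundamental group $\Z_m$. Choose a closed simply connected manifold $N_i$ with the same form as $M_i$. If the form is odd, choose it so that $\ks(N_i)=\ks(M_i)$. Theorem~\ref{thm:HK}, Lemma~\ref{lem:type} and \eqref{eq:spin} give
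\begin{equation*}
M_i\cong
\begin{cases}
N_i\# S_m&\text{in types I and II,}\\
N_i\# E_m&\text{in type III with $\tau(M_i)=0$,}\\
N_i\#\sE_m&\text{in type III with $\tau(M_i)=1$.}
\end{cases}
\end{equation*}
A summand with an even form and $\tau=1$ is not spin. So the last case occurs exactly $s$ times.
\end{proof}

\begin{proposition}\label{prop:odd}
Suppose that $\ks(M)=0$, and that $Q_M$ is odd and either indefinite or diagonalizable. Then $M$ is smoothable.
\end{proposition}
\begin{proof}
The manifold $N$ of Lemma~\ref{lem:normal} has the odd form $Q_M$. Let $N'$ be the simply connected manifold with the same form and the opposite value of $\ks$. Theorem~\ref{thm:HK} gives $N\#\sE_m\cong N'\# E_m$. Applying this $s$ times, we obtain $M\cong N''\# P'$, where $N''$ is simply connected and $P'$ is a smooth rational homology sphere. Then $\ks(N'')=0$. The form of $N''$ is diagonalizable, since every odd indefinite unimodular form is. By Theorem~\ref{thm:F}(1), $N''$ is homeomorphic to a connected sum of copies of $\CP^2$ and $-\CP^2$.
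\end{proof}

\begin{proposition}\label{prop:even}
Suppose that $\ks(M)=0$ and that $Q_M$ is even. Put $j=\lvert\sigma(M)\rvert/8$ and $b=\min\{b_2^+(M),b_2^-(M)\}$. If
\begin{equation}\label{eq:bound}
b\geq j+\tfrac12\max\{j-s,0\},
\end{equation}
then $M$ is smoothable.
\end{proposition}
\begin{proof}
Reversing the orientation if necessary, we may assume $\sigma(M)\leq0$. If $j>0$, then $b>0$ by \eqref{eq:bound}. So the form is indefinite or zero, and $Q_M=j(-E_8)\oplus bH$. Let $F$ be the closed simply connected manifold with form $-E_8$. The manifold $N$ of Lemma~\ref{lem:normal} is the sum of $j$ copies of $F$ and $b$ copies of $S^2\times S^2$. The condition $\ks(M)=0$ says that $j\equiv s\pmod2$.

We use three kinds of smoothable blocks.

(i) The sum $\sE_m\#\sE_n$ is smoothable by Proposition~\ref{prop:X}.

(ii) The sum $\sE_m\# F\#(S^2\times S^2)$ is smoothable. Indeed, an Enriques surface $W$ has $\pi_1=\Z_2$ and form $-E_8\oplus H$. By Lemma~\ref{lem:root}, the smooth manifold $W(m)$ has $\pi_1=\Z_m$ and the same form. It has type III, by Lemma~\ref{lem:type} and \eqref{eq:spin}. Theorem~\ref{thm:HK} identifies it with the stated sum.

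(iii) The sum of two copies of $F$ and three copies of $S^2\times S^2$ is homeomorphic to the $K3$ surface.

Put $c=\min\{j,s\}$. Group the summands of $M$ into $(s-c)/2$ blocks of kind (i), $c$ blocks of kind (ii), and $(j-c)/2$ blocks of kind (iii). These blocks use every $\sE_{m_i}$ and every copy of $F$. They use $c+\frac32(j-c)=j+\frac12(j-c)$ copies of $S^2\times S^2$, and this number is at most $b$ by \eqref{eq:bound}. The remaining summands are $P$ and copies of $S^2\times S^2$, which are smooth.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Condition (a) is necessary. So is (b), by Donaldson's theorem \cite{D}: a definite intersection form of a closed oriented smooth $4$-manifold is diagonalizable, whatever the fundamental group.

Conversely, assume (a) and (b). If $Q_M$ is odd, apply Proposition~\ref{prop:odd}. If $Q_M$ is even, then $j\leq1$. For $j=0$, the inequality \eqref{eq:bound} holds trivially. For $j=1$, condition (b) gives $b\geq1$, and condition (a) shows that $s$ is odd, so \eqref{eq:bound} holds again. Proposition~\ref{prop:even} completes the proof.
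\end{proof}

\section{Further remarks}
We end with a comparison with earlier examples, a geometric consequence, and a problem.

\begin{remark}\label{rem:KLT}
Kreck-L\"uck-Teichner \cite{KLT1} doubled the nucleus of an Enriques surface. The double has $\pi_1=\Z_2*\Z_2$ and $b_2=4$. It is topologically, but not smoothly, a connected sum of two non-simply connected manifolds. In the notation of Lemma~\ref{lem:normal}, it is $\sE\#\sE\#2(S^2\times S^2)$. Theorem~\ref{thm:main}(1) shows that this failure of the smooth Kneser conjecture already occurs with $b_2=0$, and for every group $\Z_m*\Z_n$ with $m$ and $n$ even.
\end{remark}

\begin{remark}
If $M$ is any connected sum of closed oriented $4$-manifolds with finite cyclic fundamental groups, then $M\#(-M)$ is smoothable. This follows from Theorem~\ref{thm:criterion}, since both the signature and $\ks$ vanish.
\end{remark}

The manifold $Y_0$ admits a metric of positive scalar curvature, because $E$ does and this property is preserved by connected sum \cite{GL1}. The next proposition shows that no smooth manifold homeomorphic to one of $Y_1,\dots,Y_k$ admits such a metric. The proof is an application of the relative index theorem of Gromov-Lawson \cite{GL2}. Ruberman-Saveliev \cite{RSa} used a related argument with Rokhlin invariants.

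\begin{proposition}
Let $M=M_1\#\cdots\# M_k$ be as in Lemma~\ref{lem:cover}, with $k\geq2$. If some smooth structure on $M$ admits a metric of positive scalar curvature, then $\tau(M_i)=0$ for all $i$.
\end{proposition}
\begin{proof}
Take $\widehat M$ and $A$ as in Lemma~\ref{lem:cover}. The lifted metric on $\widehat M$ is complete and has uniformly positive scalar curvature. Write $\pi_1(\widehat M)=\Z_m$. Since the universal cover is spin, $w_2(\widehat M)$ comes from $H^2(\Z_m;\Z_2)$. Every class in this group is the reduction of the first Chern class of a flat unitary line bundle. So $\widehat M$ has a spin$^c$ structure with flat determinant line. Over the simply connected set $\widehat M-A$, its Dirac operator is the spin Dirac operator. By the Lichnerowicz formula, the operator has index zero on $\widehat M$.

Choose a compact connected smooth submanifold $D\subset\widehat M$ containing $A$ in its interior. Choose a compact connected smooth spin manifold $W$ with the same spin boundary as $D$. Extend the metric over the spin manifold $W\cup(\widehat M-\operatorname{int}D)$. Its scalar curvature is uniformly positive outside a compact set, so its Dirac operator is Fredholm \cite{GL2}. The index is even, because the operator is quaternionic.

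The two operators agree outside compact sets. By the relative index theorem \cite[Theorem 4.18]{GL2}, the difference of their indices is the index of the corresponding operator on the closed smooth manifold $Z=D\cup(-W)$. That index is $-\sigma(Z)/8$, since the determinant line is flat. Hence $\sigma(Z)\equiv0\pmod{16}$. The sphere $\partial A$ gives $Z\cong M_i\# N$ with $N$ spin. Therefore $\tau(M_i)=\tau(Z)=0$.
\end{proof}

Theorem~\ref{thm:criterion} assumes a topological connected sum decomposition. We do not know whether this assumption can be dropped, even when $b_2=0$.

\begin{problem}
Let $M$ be a topological rational homology $4$-sphere whose fundamental group is a free product of finite cyclic groups. If $\ks(M)=0$, must $M$ be smoothable?
\end{problem}

\end{document}
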